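\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mod}{\operatorname{mod}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}
\newtheorem{mainth}{Theorem}
\theoremstyle{definition}
\newtheorem{notation}{Notation}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Simple zeros in families of polynomials]{Simple zeros and value distribution in algebraic families of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

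\begin{abstract}
Let $f$ be an algebraic family of polynomials of degree $d>1$ over a curve and let $a$ be a marked point that is not persistently preperiodic, both defined over $\Qb$. We prove that all but finitely many of the parameters at which $a$ lands on a repelling cycle, without passing through a critical point, are simple zeros of $f^n(a)-f^m(a)$. The finite exceptional set is independent of $m$ and $n$. This extends the transversality known in the unicritical family to every such pair, and is a dynamical counterpart of a theorem of Corvaja--Demeio--Masser--Zannier and Ulmer--Urz\'ua on elliptic surfaces. The proof combines a parapuzzle of degree one, the rigidity of local symmetries of Julia sets, and an arithmetic estimate along whole orbits.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $B$ be a smooth irreducible affine curve over $\Qb\subset\bC$, and let
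\[
 f:B\times\bC\to\bC,\qquad f(\lambda,z)=f_\lambda(z),
\]
be an {\itshape algebraic family of polynomials} of degree $d>1$: the coefficients belong to $\Qb[B]$, and the leading one has no zero. Let $a\in\Qb[B]$ be a {\itshape marked point}, and set
\[
 a_n(\lambda):=f_\lambda^n(a(\lambda))\qquad(n\ge0).
\]
We always assume that $a$ is not persistently preperiodic, that is, $a_n\not\equiv a_m$ for $n>m$. The zeros of the functions $a_n-a_m$ are the {\itshape preperiodic parameters} of $a$.

For $f_\lambda(z)=z^d+\lambda$ and $a\equiv0$, all zeros of $a_n$ are simple by Gleason and Douady--Hubbard \cite{DH}. This fact enters Okuyama's Nevanlinna theoretic estimate \cite{Okuyama} of the speed of their equidistribution. Equidistribution of preperiodic parameters is now known for general pairs $(f,a)$; see Dujardin--Favre \cite{DF} and Favre--Gauthier \cite{FGcont,FGbook}. In the language of value distribution, these results describe the counting functions of the $a_n-a_m$. Our aim is to control the {\itshape ramification term}, for all $m$ and $n$ at once.

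\begin{notation}
Let $K_\lambda$ and $J_\lambda$ be the filled-in Julia set and the Julia set of $f_\lambda$, and let $g_\lambda:=\lim_nd^{-n}\log^+|f_\lambda^n|$. For a holomorphic function $b$ on an open subset of $B$, set $b_n(\lambda):=f_\lambda^n(b(\lambda))$ and $G_b(\lambda):=g_\lambda(b(\lambda))$. We normalize $\rd\rd^c\log|z|=\delta_0$, and set $\mu_a:=\rd\rd^cG_a$. The support $X$ of $\mu_a$ is the {\itshape activity locus} of $a$. The letters $C$ and $\gamma$ denote positive constants, which may change from line to line.
\end{notation}

\subsection{Main result}
Let $\lambda_0$ be a preperiodic parameter. Let $m$ and $p$ be the exact preperiod and period of $a(\lambda_0)$, and let $\rho$ be the multiplier of the cycle on which it lands. We call $\lambda_0$ {\itshape regular} if the orbit of $a(\lambda_0)$ contains no critical point and $\rho$ is not a root of unity. In that case all the functions $a_{n'}-a_n$ that vanish at $\lambda_0$ do so to the same order. We call $\lambda_0$ {\itshape transversal} if this order is $1$.

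\begin{mainth}\label{th:main}
Let $(f,a)$ be as above. Then all but finitely many regular preperiodic parameters with $|\rho|>1$ are transversal.
\end{mainth}

Thus the ramification of $a_n-a_m$ at such parameters is bounded by one fixed divisor on $B$. Exceptions do occur, since $a$ can be chosen tangent to finitely many periodic curves by interpolation. The condition on critical points cannot be dropped: if a critical point is persistently preperiodic, every parameter at which the orbit of $a$ meets it is a multiple zero.

Transversality is classical for {\itshape critical} points, in the full space of polynomials and in subfamilies cut out by critical relations; see \cite{DH,HT,LSvS,BY}. Those results do not prevent an arbitrary curve from being tangent to infinitely many of the hypersurfaces defined by critical relations. Applied to a critical value, Theorem \ref{th:main} excludes this at regular repelling parameters. For general marked points, transversal parameters are dense in $X$ by an argument of Dujardin \cite{Dujardin} (see \cite{FGbook}), and Ghioca--Nguyen--Tucker \cite{GNT} studied the existence of a simple zero with prescribed preperiod and period. Our model is the theorem of Corvaja--Demeio--Masser--Zannier \cite{CDMZ} and Ulmer--Urz\'ua \cite{UU1,UU2} that a non-torsion section of an elliptic surface is tangent to torsion multisections at only finitely many points. Their proofs use the Betti foliation, which has no counterpart when $f$ bifurcates.

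\subsection{The connected and the disconnected cases}
Theorem \ref{th:main} is the union of the following two results, each of which gives more in its own case. The first holds for pairs defined over $\bC$.

\begin{mainth}\label{th:conn}
Let $f$ be monic and centered, and let $\mathsf g$ be the genus of $B$. Suppose that $X\ne\emptyset$ and that $J_\lambda$ is connected for every $\lambda\in X$. Then there is $j\ge0$ such that $g_\lambda(c)<d^jG_a(\lambda)$ whenever $G_a(\lambda)>0$ and $f_\lambda'(c)=0$. For any such $j$, at most
\[
 2d^j\mu_a(B)+2\mathsf g-2
\]
regular preperiodic parameters with $|\rho|>1$ are not transversal.
\end{mainth}

\begin{mainth}\label{th:disc}
Suppose that $J_\lambda$ is disconnected for some $\lambda\in X$.
\begin{enumerate}
\item[(i)] All but finitely many regular preperiodic parameters, repelling or not, are transversal.
\item[(ii)] Suppose that $a$ is a marked critical point. Consider the parameters at which $a$ is periodic, of any period $p$, and is the only critical point in its cycle. All but finitely many of them are simple zeros of $a_p-a$.
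\end{enumerate}
\end{mainth}

For Theorem \ref{th:disc} we construct an open set meeting $X$ on which the parapuzzle of $a$ has degree one. This excludes repelling tangencies there, and by equidistribution every preperiodic parameter of large degree has Galois conjugates in this set. The main difficulty is that the cycle need not be repelling at these conjugates. We overcome it by showing that the critical points unrelated to $a$ escape much more slowly than $a$ (Theorem \ref{th:slow}), and that most conjugates are expanding along almost their whole orbit (Lemma \ref{th:shrink}).

\begin{remark}
We do not treat parabolic cycles, non-repelling cycles in the connected case, transcendental coefficients in the disconnected case, or families of rational functions.
\end{remark}

\subsection{Organization of the article}
Section \ref{sec:background} collects background, and Section \ref{sec:conn} proves Theorem \ref{th:conn}. Sections \ref{sec:para} and \ref{sec:Galois} prepare the analytic and the arithmetic tools for Theorem \ref{th:disc}, which is proved in Section \ref{sec:disc}.

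\section{Background from the study of the pair $(f,a)$}\label{sec:background}

In proving Theorems \ref{th:main} and \ref{th:disc}, we may remove finitely many points from $B$ and pass to a finite unramified cover. So we assume that $f$ is monic and centered. From Section \ref{sec:para} on, we also assume that its critical points are pairwise disjoint marked points of constant multiplicities, and that everything is defined over a number field $\bK\subset\bC$.

\subsection{Green functions and Poincar\'e functions}
The function $g_\lambda(z)$ is continuous and plurisubharmonic, and $g_\lambda\le C\dist(\cdot,K_\lambda)^\alpha$ for some $\alpha>0$, locally uniformly in $\lambda$. The equilibrium measure $\omega_\lambda$ of $K_\lambda$ has logarithmic potential $g_\lambda$ and satisfies $\int\log|f_\lambda'|\rd\omega_\lambda\ge\log d$. The B\"ottcher coordinate $\varphi_\lambda$ is defined where $g_\lambda$ exceeds its values at all critical points, and $\log|\varphi_\lambda|=g_\lambda$. A marked point $b$ is {\itshape active} at the points of $\partial\{G_b=0\}$, which is the support of $\rd\rd^cG_b$ and has no isolated point. It is {\itshape passive} elsewhere.

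Let $x(\lambda)$ be a holomorphically moving repelling point of period $r$ and multiplier $\rho(\lambda)$. Its Poincar\'e function $\psi_\lambda$ is entire and satisfies
\[
 \psi_\lambda(0)=x(\lambda),\qquad\psi_\lambda'(0)\neq0,\qquad f_\lambda^r(\psi_\lambda(t))=\psi_\lambda(\rho(\lambda)t).
\]
It takes every value in $J_\lambda$, and its critical values are postcritical points. Suppose that $b(\lambda)=\psi_\lambda(u(\lambda))$, where $u$ vanishes to order $e$ at $\lambda_0$. Then for suitable $\beta_k\to0$ and $\lambda=\lambda_0+\beta_ks$,
\begin{equation}\label{eq:rescale}
 \rho(\lambda)^ku(\lambda)\to s^e\quad\text{and}\quad b_{kr}(\lambda)\to\psi_{\lambda_0}(s^e)
\end{equation}
locally uniformly in $s\in\bC$ (cf.\ Tan Lei \cite{Tan}). In particular, every preperiodic parameter with $|\rho|>1$ lies in $X$. So Theorem \ref{th:main} does follow from Theorems \ref{th:conn} and \ref{th:disc}.

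\subsection{Favre--Gauthier's theory}
We use \cite[Main Theorem and Corollary 2]{FGcont}, the latter combined with the equidistribution theorem of Thuillier and Yuan, and \cite[Theorem B]{FGbook}.

\begin{theorem}[Favre--Gauthier]\label{th:FG}
Suppose that $X\neq\emptyset$.
\begin{enumerate}
\item[(i)] In a local coordinate $t$ at a puncture of $B$, we have $G_a=\beta\log|t|^{-1}+h$, where $\beta\ge0$ and $h$ is continuous at $0$. If $\beta=0$ and $f$ does not extend holomorphically to $t=0$, then $h(0)=0$. This holds over $\bC$.
\item[(ii)] The preperiodic parameters have bounded height. The Galois orbits over $\bK$ of any sequence of distinct preperiodic parameters equidistribute towards $\mu_a/\mu_a(B)$.
\item[(iii)] Suppose that some $J_\lambda$ is disconnected. If a marked point $b$ is active somewhere and shares infinitely many preperiodic parameters with $a$, then $a$ and $b$ have the same preperiodic parameters.
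\end{enumerate}
\end{theorem}

In case (iii), $b$ is said to be {\itshape entangled} with $a$.

\subsection{Branner--Hubbard's puzzle}\label{sec:puzzle}
Let $f=f_\lambda$ have disconnected Julia set, and drop $\lambda$ from the notation. Fix $R$ such that $R>d\cdot g(c)$ and $R\notin d^{\bZ}g(c)$ for every critical point $c$, and set $\epsilon_n:=R/d^n$. The components of $\{g<\epsilon_n\}$ are the {\itshape pieces} of depth $n$ (cf.\ \cite{BH}), and $P_n(z)$ is the one containing $z$. The map $f^n$ sends each piece $P$ of depth $n$ properly onto the Jordan domain $V:=\{g<R\}$. We write $\deg P$ for its degree, so that $\omega(P)=d^{-n}\deg P$.

For a connected set $A'\Subset A$, let $\Mod(A,A')$ be the extremal length of the curves joining $A'$ to $\partial A$. If $A$ is simply connected and $\Mod(A,A')$ is large, then every holomorphic function on $A$ bounded by $1$ has small oscillation on $A'$. The Dirichlet integral of $g$ over $P_j(z)\cap\{g>\epsilon_{j+1}\}$ is $2\pi\omega(P_j(z))(\epsilon_j-\epsilon_{j+1})$. So Gr\"otzsch's inequality gives
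\begin{equation}\label{eq:mod}
 \Mod(P_n(z),P_{n'}(z))\ge m_0\sum_{n\le j<n'}\frac1{\deg P_j(z)},\qquad m_0:=\frac{R(d-1)}{2\pi d}.
\end{equation}
We call $z\in K$ a {\itshape point component} if $\{z\}$ is a component of $K$.

\begin{lemma}\label{th:pieces}
The number of pieces of depth $n$ grows exponentially. Every piece contains infinitely many repelling periodic point components, and each of them remains a point component under small perturbations of $f$. Moreover, $\omega$-almost every point is a point component.
\end{lemma}

\begin{proof}
There are two distinct pieces $P',P''$ of some depth $\ell_0$. So every piece of depth $n$ contains two pieces of depth $n+\ell_0$.

Every piece $Q$ of depth $N\ge1$ contains a fixed point of $f^N$, since $Q\Subset V$. Given a piece $P$ of depth $n$, take pieces $Q\subset P$ whose images under $f^n,f^{n+\ell_0},\dots$ visit $P'$ exactly $k$ times and then $P''$, for $k=1,2,\dots$. This gives infinitely many periodic components of $K$ in $P$. All but finitely many of them have no critical point in their cycle. For these, some $f^N:P_{j+N}\to P_j$ is conformal, so the component is a single repelling point. This configuration persists under perturbation.

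The degree of $f^{\ell_0}$ on a piece of depth $\ge\ell_0$ is less than $d^{\ell_0}$, so $\omega(P)$ decays exponentially with the depth of $P$. By the invariance of $\omega$, the integrals $\int\log\deg P_n(z)\,\rd\omega(z)$ are therefore bounded. Hence $\liminf_n\deg P_n(z)<\infty$ almost everywhere, and \eqref{eq:mod} completes the proof.
\end{proof}

We also need the following case of a theorem of Levin \cite{Levin}; see \cite[\S2.2]{DFG}.

\begin{theorem}[Levin]\label{th:Levin}
Let $J$ be a disconnected Julia set, and let $D$ be a disk meeting $J$. A normal family of holomorphic maps $\sigma$ on $D$ with $\sigma^{-1}(J)=J\cap D$ is finite if it has no constant limit.
\end{theorem}

\section{Proof of Theorem \ref{th:conn}}\label{sec:conn}

Let $\overline B$ be the smooth completion of $B$. The function $M(\lambda):=\max\{g_\lambda(c):f_\lambda'(c)=0\}$ is continuous and subharmonic on $B$, vanishes on $X$, and is $O(\log|t|^{-1})$ at the punctures.

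Consider a puncture to which $f$ does not extend. There $M\to\infty$ \cite{BH}, so $X$ stays away from the puncture and $G_a$ is harmonic near it. By Theorem \ref{th:FG}(i), either $G_a$ has a logarithmic pole there or it vanishes identically nearby. It follows that $G_a$ extends continuously to $\overline B\to[0,\infty]$, and that $f$ is holomorphic on $\{0<G_a<\infty\}$ and near its boundary, apart from the poles of $G_a$. For large $C$, the function $M-CG_a$ is subharmonic on this set, negative near the poles, and zero on the rest of the boundary. Hence $M\le CG_a$ there, which gives $j$.

We replace $a$ by $a_j$, which preserves the parameters to be counted. Then
\[
 \Phi(\lambda):=\varphi_\lambda(a(\lambda))
\]
is a proper holomorphic map from $\{G_a>0\}\subset\overline B$ onto $\{1<|w|\le\infty\}$, of degree $q:=\mu_a(B)$. For a regular value $\varepsilon>0$ of $G_a$, set $\Sigma:=\{G_a\le\varepsilon\}$ and $\Sigma':=\{G_a\ge\varepsilon\}$. Their common boundary has at most $q$ components, so
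\[
 \chi(\Sigma)\le q,\qquad\chi(\Sigma')\le q,\qquad\chi(\Sigma)+\chi(\Sigma')=2-2\mathsf g.
\]
By the Riemann--Hurwitz formula, $\Phi$ has $q-\chi(\Sigma')\le2q+2\mathsf g-2$ critical points in $\Sigma'$. As $\varepsilon$ is arbitrary, $\Phi$ has only finitely many critical points.

Let $\lambda_0$ be regular and non-transversal, with $|\rho|>1$. Since $J_{\lambda_0}$ is connected, an external ray of some rational angle $\theta$ lands at $a(\lambda_0)$ \cite[\S18]{Milnor}. This ray is stable under perturbation \cite[Expos\'e VIII]{DH}. That is, its point $R_s(\lambda)$ of potential $s$ is holomorphic on a fixed neighborhood of $\lambda_0$, and converges uniformly as $s\to0$ to the continuation $R_0$ of the preperiodic point $a(\lambda_0)$.

The function $a-R_0$ has a multiple zero at $\lambda_0$. So for small $s>0$, the function $a-R_s$ has at least two zeros near $\lambda_0$, and $\Phi=e^{s+2\pi i\theta}$ at each of them. They are simple, because $\Phi$ has no critical point on low levels. As $s$ varies, they trace at least two disjoint arcs landing at $\lambda_0$. Thus, for small $\varepsilon$, there is a short arc in $\Sigma$ through $\lambda_0$ joining two distinct points of $\partial\Sigma$ with the same value of $\Phi$.

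Given $N$ such parameters, choose $\varepsilon$ so small that the $N$ arcs are disjoint, and cut $\Sigma$ along them. The Euler characteristic increases by $N$. On each resulting component, the total increment of $\arg\Phi$ along the part of its boundary lying in $\partial\Sigma$ is a positive multiple of $2\pi$. These increments add up to $2\pi q$, so there are at most $q$ components. Hence $\chi(\Sigma)+N\le q$, and $N\le2q+2\mathsf g-2$. \qed

\section{A parapuzzle of degree one}\label{sec:para}

From now on, $J_\lambda$ is disconnected for some $\lambda\in X$. We also assume that no $a_j$ is identically critical, since otherwise there is no regular parameter.

\subsection{The choice of a base parameter}
A periodic point $b$ moving holomorphically over a disk $U$ is called {\itshape persistent} if it is attracting throughout $U$, or if its multiplier is a constant of modulus $1$ and not a root of unity. There are finitely many such $b$, since a polynomial has finitely many non-repelling cycles.

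\begin{lemma}\label{th:U}
There are a disk $U\Subset B$ meeting $X$ and constants $R,r_0>0$ with the following properties.
\begin{enumerate}
\item[(U1)] Every critical point $c$ is escaping $(G_c>0$ on $\overline U)$, or satisfies $G_c\equiv0$ on $U$, or is active at every point of $X\cap U$. At least one is escaping.
\item[(U2)] For $\lambda\in X\cap U$, every attracting periodic point of $f_\lambda$ is persistent. For every persistent $b$ and every $\lambda\in U$, we have $\{|z-b(\lambda)|<r_0\}\subset K_\lambda$.
\item[(U3)] If $G_c\equiv0$ on $U$ and $b$ is persistent, then each $c_j-b$ vanishes either identically or nowhere on $U$.
\item[(U4)] For every escaping $c$, we have $R>d\cdot G_c$ and $R\notin d^{\bZ}G_c$ on $\overline U$.
\item[(U5)] There are $d+1$ distinct repelling cycles of point components moving holomorphically over $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Among the $\lambda\in X$ with disconnected $J_\lambda$, choose one that maximizes the number of passive critical points plus the number of attracting cycles. Passivity and attraction are open conditions. So a small disk $U$ about this point satisfies (U1) and the first half of (U2). From now on we may shrink $U$ about any point of $X\cap U$.

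A constant multiplier is algebraic. If it has modulus $1$ and is not a root of unity, it is Diophantine by Baker's theorem on linear forms in logarithms. The second half of (U2) thus follows from Siegel's linearization theorem, which is locally uniform in the parameter.

For (U3), we first avoid the isolated parameters at which the local degree at a persistent point jumps. Let $b$ have period $p$. Suppose that $c_j(\lambda_1)=b(\lambda_1)$ for some $\lambda_1\in U$, and that no $c_{j+np}-b$ vanishes identically. These functions form a normal family, and their zero sets increase with $n$. If $b$ is attracting, they tend to $0$, so their zero sets stabilize on compact sets. If $b$ is indifferent, linearization near $\lambda_1$ shows that no limit vanishes identically, and again the zero sets stabilize on compact sets. So (U3) fails only because of a discrete set, which we avoid.

Finally, (U4) and (U5) follow by shrinking $U$, using Lemma \ref{th:pieces}.
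\end{proof}

\begin{lemma}\label{th:base}
There is a regular and transversal parameter $\lambda_*\in X\cap U$ at which $a$ lands on a repelling cycle of point components.
\end{lemma}

\begin{proof}
By Zalcman's lemma, a rescaled subsequence of $(a_n)$ near a point of $X\cap U$ converges to a non-constant entire function. By Nevanlinna's second main theorem, this function has at most two totally ramified finite values. So for some $n$ and some periodic point $x$ from (U5), the function $a_n-x$ has a simple zero $\lambda'\in U$.

Let $r$ be the period of $x$, and let $\psi$ be its Poincar\'e function at $\lambda'$. Choose $x'$ in another cycle from (U5) that is not postcritical at $\lambda'$. There is $t_0\neq0$ with $\psi(t_0)=x'(\lambda')$, and $\psi'(t_0)\ne0$. By \eqref{eq:rescale}, $a_{n+kr}-x'$ has a simple zero $\lambda_k\neq\lambda'$ tending to $\lambda'$, at which $(f^{kr})'(a_n)\neq0$. For large $k$, none of $a_0,\dots,a_{n-1}$ is critical at $\lambda_k$ either. Take $\lambda_*:=\lambda_k$.
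\end{proof}

We write $f_*,g_*,K_*,\omega_*$ for the objects attached to $\lambda_*$.

\subsection{Parapieces}
Let $\Omega_n(\lambda_0)$ be the component of $\{G_a<\epsilon_n\}$ containing $\lambda_0$. By \eqref{eq:rescale}, there are arbitrarily small Jordan curves around $\lambda_*$ on which $G_a>0$. So $\Omega_n(\lambda_*)$ shrinks to $\lambda_*$.

Fix $n$ with $\Omega_n(\lambda_*)\Subset U$, and let $c$ be a non-escaping critical point. By (U1), $G_c=0$ on $X\cap U$. The function $G_c-CG_a$ is subharmonic off $X$, and negative on $\partial\Omega_n(\lambda_*)$ for large $C$. Hence $G_c\le CG_a$ on $\Omega_n(\lambda_*)$. Replacing $a$ by an iterate, which is harmless for Theorem \ref{th:disc}(i), we may assume that near $\lambda_*$
\begin{equation}\label{eq:dom}
 G_c\le d^{-2}G_a\quad\text{for every non-escaping }c,
\end{equation}
and that $a-x$ has a simple zero at $\lambda_*$, where $x$ is a periodic point from (U5).

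Fix $n_0$ so large that \eqref{eq:dom} holds on $\Omega_{n_0-1}(\lambda_*)\Subset U$ and $a-x$ has no other zero there. Set $\Omega^*:=\Omega_{n_0}(\lambda_*)$. A {\itshape parapiece} of depth $n\ge n_0$ is a component of $\{G_a<\epsilon_n\}$ contained in $\Omega^*$. It is simply connected by the maximum principle. By (U4) and \eqref{eq:dom}, the levels $\epsilon_j$, $j\le n+2$, of $g_\lambda$ contain no critical or precritical point when $\lambda$ is in such a parapiece. So {\itshape the pieces of depth $\le n+2$ move continuously over it, and no critical point meets their boundaries.} The same holds over $\Omega_{n_0-1}(\lambda_*)$ with $n=n_0-1$.

\begin{lemma}\label{th:one}
Let $\Omega$ be a parapiece of depth $n$, and set $P(\lambda):=P_n(a(\lambda))$ for $\lambda\in\Omega$. Then $\mu_a(\Omega)=d^{-n}\deg P$. Moreover, if $w$ is holomorphic on $\Omega$ with $w(\lambda)\in P(\lambda)$ and $\sup_\Omega G_w<\epsilon_n$, then $a-w$ has exactly one zero in $\Omega$, and this zero is simple.
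\end{lemma}

\begin{proof}
The closures of the $P(\lambda)$ extend to a disk bundle over the component of $\{G_a<\epsilon_{n-1}\}$ containing $\Omega$. In a trivialization, $a$ becomes a proper continuous map from $\Omega$ to an open disk. Let $\nu(\Omega)$ be its degree. For every continuous section $w$ of $P$ with $\sup G_w<\epsilon_n$, it is the winding number of $a-w$ along a Jordan curve close to $\partial\Omega$.

Near $\partial\Omega$ we have $d^nG_a=\log|\varphi_\lambda(a_n)|$, and so
\[
 d^n\mu_a(\Omega)=\nu(\Omega)\deg P.
\]
Since $G_a$ is not harmonic on $\Omega$, this gives $\nu(\Omega)\ge1$.

Let $\Omega'\subset\Omega$ be a parapiece of depth $n+1$. Its family of pieces $P'$ extends over $\overline\Omega$. Taking for $w$ a continuous section of $P'$, we see that $\nu(\Omega)$ is the sum of the $\nu(\Omega'')$ over the parapieces $\Omega''\subset\Omega$ of depth $n+1$ on which $a\in P'$. Hence $\nu(\Omega')\le\nu(\Omega)$. Finally, the choice $w=x$ gives $\nu(\Omega^*)=1$. So $\nu\equiv1$.
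\end{proof}

In particular, every parapiece meets $X$. For $\lambda_0\in\Omega^*$ with $G_a(\lambda_0)=0$, the proof of \eqref{eq:mod} now gives
\begin{equation}\label{eq:pmod}
 \Mod(\Omega_n(\lambda_0),\Omega_{n'}(\lambda_0))\ge m_0\sum_{n\le j<n'}\frac1{\deg P_j(a(\lambda_0))}.
\end{equation}

\subsection{Slow critical points}
We call a critical point $c$ {\itshape slow} if $G_c\le CG_a^{1+\eta}$ near $\lambda_*$ for some $C,\eta>0$.

\begin{theorem}\label{th:slow}
Every non-escaping critical point is slow or entangled with $a$.
\end{theorem}

The idea of extracting a local symmetry of a Julia set from two marked points by rescaling is due to Ji--Xie \cite{JX}; see also \cite{DFG}. Here we start from an inequality only, and the symmetry comes from the equality case of the maximum principle.

\begin{proof}
We may assume that $c$ is active on $X\cap U$ and is not entangled. Let $\lambda_0\in X\cap\Omega^*$, and write $z_k:=a_k(\lambda_0)$ and $\Omega_n:=\Omega_n(\lambda_0)$. Set
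\[
 \kappa_n:=\max_{\partial\Omega_n}G_c/\epsilon_n.
\]
By the maximum principle, $G_c\le\kappa_nG_a$ on $\Omega_n$. So $\kappa_{n+1}\le\kappa_n\le d^{-2}$.

Fix $\ell\ge2$ so large that $f_*$ has more than $2d\ell+1$ pieces of depth $\ell$ and that $\epsilon_\ell<G_{c'}$ on $\overline U$ for every escaping $c'$. For $k\ge0$ and a critical point $c'$, set
\[
 e(k,c'):=\sup\{n\ge k:c'(\lambda_0)\in P_{n-k}(z_k)\}\le\infty.
\]
Call $n$ {\itshape good} if at most $2d\ell$ pairs $(k,c')$ satisfy $k<n\le e(k,c')<n+\ell$. Each pair is counted for at most $\ell$ values of $n$. So for every $N$, at least half of the integers in $[1,N]$ are good.

\begin{claim}\label{cl:decay}
There are $n_1$ and $\theta<1$ such that $\kappa_{n+1}\le\theta\kappa_n$ for every $\lambda_0\in X\cap\Omega_{n_1}(\lambda_*)$ and every good $n\ge n_1$.
\end{claim}

The claim gives $\kappa_n\le C\theta^{n/2}$ uniformly in $\lambda_0$. Since every parapiece meets $X$, it follows that $c$ is slow. So suppose that the claim fails. Then there is a sequence of parameters $\lambda_0$ and good integers $n\to\infty$, indexed by $i$, such that $\Omega_n$ shrinks to $\lambda_*$ and $\kappa_{n+1}/\kappa_n\to1$. We pass to subsequences freely.

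\smallskip
{\itshape Step 1: a local symmetry.}
For $\lambda\in\Omega_n$, the critical values of $f_\lambda^n$ on $P_n(a(\lambda))$ are the points $c'_{n-k}(\lambda)$ with $k<n\le e(k,c')$. For large $i$ all these pairs have $k\ge\ell$, since the orbit of $a(\lambda_*)$ consists of non-critical point components. If $c'$ is non-escaping, then $G_{c'_{n-k}}<\epsilon_\ell$ on $\Omega_n$ by \eqref{eq:dom}, so $c'_{n-k}$ stays in one piece of depth $\ell$. That piece is the continuation of $P_\ell(z_n)$ if $e(k,c')\ge n+\ell$. As $n$ is good, at most $2d\ell+1$ pieces of depth $\ell$ are occupied in this way. We may assume that the continuation of a fixed piece $D$ of $f_*$ of depth $\ell$ is never occupied.

Let $\lambda'\in\partial\Omega_{n+1}$ realize $\kappa_{n+1}$, and let $y$ be the limit of $a_n(\lambda')$. Then $g_*(y)=\epsilon_1$, so $y$ is not postcritical by (U4). Choose a Jordan domain $E\Subset\{g_*<R\}$ containing $\overline D\cup\{y\}$, whose closure avoids the escaping postcritical points and the closures of the other pieces of depth $\ell$.

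For large $i$ and every $z\in E$, the solutions of $f_\lambda^n(w)=z$ in $P_n(a(\lambda))$ are simple, so they are holomorphic functions on $\Omega_n$. By Lemma \ref{th:one}, $a_n-z$ has only simple zeros in $\Omega_n$. Hence $a_n$ has an inverse branch $\Lambda_i:E\to\Omega_n$ whose image contains $\lambda'$.

Choose $n'$ with $d^{n'-n}\kappa_n\in[1,d)$, and set $h_i:=c_{n'}\circ\Lambda_i$. Then
\begin{equation}\label{eq:hi}
 g_{\Lambda_i(z)}(h_i(z))\le d^{n'-n}\kappa_n\cdot g_{\Lambda_i(z)}(z)\qquad(z\in E).
\end{equation}
So $h_i\to h$, and $g_*\circ h\le\kappa g_*$ on $E$ for some $\kappa\in[1,d]$, with equality at $y$. The set $E\setminus K_*$ is connected, so the maximum principle gives $g_*\circ h=\kappa g_*$ on $E$.

\smallskip
{\itshape Step 2: a periodic point of the symmetry.}
By Lemma \ref{th:pieces}, there is a repelling periodic point component $\xi\in D$ outside the cycle of $x(\lambda_*)$. Let $j$ run through the multiples of its period. The maps $\sigma_j:=f_*^{j}\circ h\circ f_*^{-j}$ are defined on a fixed disk about $\xi$ and satisfy $g_*\circ\sigma_j=\kappa g_*$. By Theorem \ref{th:Levin}, $\sigma_{j_0}=\sigma_{j_0+r}$ for some $j_0$ and $r>0$. So $H:=f_*^{j_0}\circ h$ commutes with $f_*^r$ near $\xi$.

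Let $e$ be the local degree of $H$ at $\xi$, and let $\rho:=(f_*^r)'(\xi)$. Then $\zeta:=H(\xi)$ is a fixed point of $f_*^r$ with multiplier $\rho^e$. Let $\psi^\xi_\lambda$ and $\psi^\zeta_\lambda$ be the Poincar\'e functions of the continuations of $\xi$ and $\zeta$. By the commutation relation, we can normalize them so that $H(\psi^\xi_*(t))=\psi^\zeta_*(t^e)$ near $0$. Let $\cK$ and $\cK'$ be the preimages of $K_*$ under $\psi^\xi_*$ and $\psi^\zeta_*$. Then $t\in\cK$ if and only if $t^e\in\cK'$. We need the following fact.
\begin{enumerate}
\item[$(*)$] Among the polynomials $u$ of degree $\le e$ with $u(\cK)\subset\cK'$, the polynomial $t^e$ is isolated.
\end{enumerate}
Indeed, suppose that such polynomials $u_k\ne t^e$ tend to $t^e$. Along a subsequence,
\[
 A_k(t):=t\,(u_k(t)/t^e)^{1/e}=t+\delta_k(v(t)+o(1))
\]
locally uniformly on $\bC\setminus\{0\}$, where $\delta_k\downarrow0$ and $v\not\equiv0$ is rational. Each $A_k$ sends points of $\cK$ into $\cK$. By Lemma \ref{th:pieces}, $\cK$ has a one-point component $t_1\neq0$ with $v(t_1)\ne0$. Surround it by a Jordan curve $\Gamma\subset\bC\setminus\cK$, so small that $|v-v(t_1)|<|v(t_1)|/2$ inside. The $A_k$-orbit of $t_1$ stays in $\cK$ and drifts in the direction $v(t_1)$ with steps $O(\delta_k)$. So it comes within $O(\delta_k)$ of $\Gamma$, which is absurd for large $k$. This proves $(*)$.

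\smallskip
{\itshape Step 3: common preperiodic parameters.}
For $t$ in a fixed small disk about $0$, let $\lambda_i(t)\in\Lambda_i(E)$ be the solution of $a_n(\lambda)=\psi^\xi_\lambda(t)$ with $a_n(\lambda)$ near $\xi$. Define $u_i$ by
\[
 c_{n'+j_0}(\lambda_i(t))=\psi^\zeta_{\lambda_i(t)}(u_i(t)).
\]
Then $u_i\to t^e$, and \eqref{eq:hi} gives
\begin{equation}\label{eq:ui}
 g_\lambda(\psi^\zeta_\lambda(u_i(t)))\le Cg_\lambda(\psi^\xi_\lambda(t)),\qquad\lambda=\lambda_i(t).
\end{equation}

We show that $u_i(0)=0$ for large $i$. Suppose not. Let $\rho_i\to\rho$ and $\rho_i'\to\rho^e$ be the multipliers of $\xi$ and $\zeta$ under $f^r$ at $\lambda_i(0)$. Set
\[
 u_{i,j}(s):=(\rho_i')^ju_i(s/\rho_i^j),
\]
and let $\Delta_{i,j}$ be the distance between $s^e$ and the Taylor polynomial of degree $e$ of $u_{i,j}$. We have $\Delta_{i,0}\to0$ and $\Delta_{i,j+1}\le C\Delta_{i,j}+o(1)$ as $i\to\infty$. Since $u_i(0)\neq0$, we also have $\Delta_{i,j}\to\infty$ as $j\to\infty$.

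Fix a small $\delta>0$, and let $j=j(i)$ be the first index with $\Delta_{i,j}\ge\delta$. Then $j(i)\to\infty$, so the terms of degree $>e$ disappear in the limit. Thus $u_{i,j(i)}$ converges locally uniformly on $\bC$ to a polynomial $u$ of degree $\le e$, whose distance to $s^e$ lies in $[\delta,C\delta]$.

Multiply \eqref{eq:ui} by $d^{jr}$ and put $t=s/\rho_i^j$. Since $\lambda_i(t)-\lambda_i(0)=O(|\rho_i|^{-j})$, the $j$-th powers of the multipliers at $\lambda_i(t)$ and at $\lambda_i(0)$ have ratio tending to $1$. In the limit,
\[
 g_*\circ\psi^\zeta_*\circ u\le Cg_*\circ\psi^\xi_*.
\]
So $u(\cK)\subset\cK'$, which contradicts $(*)$ for small $\delta$.

Hence both $a$ and $c$ are preperiodic at $\lambda_i(0)$ for large $i$. These parameters tend to $\lambda_*$, and they differ from it because $\xi$ is not in the cycle of $x(\lambda_*)$. So there are infinitely many of them, and $c$ is entangled by Theorem \ref{th:FG}(iii). This contradiction proves Claim \ref{cl:decay}.
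\end{proof}

\section{Galois conjugates of preperiodic parameters}\label{sec:Galois}

Let $(\lambda_i)$ be a sequence of distinct preperiodic parameters, with preperiods $m=m_i$ and periods $p=p_i$. Then $m+p\to\infty$, and we assume that $p$ is constant or tends to $\infty$. Let $Y$ denote either the {\itshape orbit} of $a(\lambda_i)$ or, if $p\to\infty$, its {\itshape cycle}. Set $N:=\#Y$ and $y_k:=f_{\lambda_i}^k(y_0)$, where $y_0=a(\lambda_i)$ for the orbit and $y_0=a_m(\lambda_i)$ for the cycle.

The next lemma applies the methods of M.~Baker \cite{Baker} and Favre--Rivera-Letelier \cite{FRL} to orbit segments.

\begin{lemma}\label{th:typical}
After replacing each $\lambda_i$ by a suitable Galois conjugate over $\bK$, we have $\lambda_i\to\lambda_*$, and the following hold for both choices of $Y$ and all large $i$.
\begin{enumerate}
\item[(T1)] For every $\varepsilon>0$, the uniform measures on $\{y_k:k\in I\}$ converge to $\omega_*$, uniformly over the intervals $I\subset[0,N)$ of length $\ge\varepsilon N$.
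\item[(T2)] For every $r\in(0,1)$,
\[
 \sum_{y,y'\in Y,\ y\ne y'}\log^+\frac r{|y-y'|}\le C(N^2r^\alpha+N\log^2N).
\]
\item[(T3)] Let $y\in Y$ have at least $N^{3/5}$ distinct iterates. If $y'\ne y$ is a point of $Y$ or a preperiodic critical point, then $|y-y'|\ge\exp(-N^{3/5})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f=f_{\lambda_i}$. Let $S\subset\bK(\lambda_i)$ consist of $n\ge2$ preperiodic points. For a place $v$ of $\bK(\lambda_i)$, set
\[
 E_v(S):=\sum_{z,z'\in S,\ z\ne z'}\log|z-z'|_v.
\]
Let $R_v\geq1$ be the largest $v$-adic size of a coefficient of $f$, multiplied by $d+1$ if $v$ is archimedean. Every preperiodic point has size at most $R_v$.

For $j=\sum_ke_kd^k$ written in base $d$, the polynomial $\prod_k(f^k)^{e_k}$ is monic of degree $j$. Using these polynomials in the Vandermonde determinant, Hadamard's inequality gives $E_v(S)\le Cn\log n\log R_v$. The coefficients of $f$ have bounded height by Theorem \ref{th:FG}(ii). So the product formula and Markov's inequality show that
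\begin{equation}\label{eq:energy}
 \sum_{z\neq z'}\log|z-z'|\ge-n\log^2n
\end{equation}
for all but a proportion $O(1/\log n)$ of the conjugates.

Consider a conjugate in $U$ satisfying \eqref{eq:energy}. Let $\nu_r$ be the average of the uniform measures on the circles of radius $r$ about the points of $S$, and let $I(\nu):=-\iint\log|z-z'|\,\rd\nu\,\rd\nu$. Then
\[
 0\le I(\nu_r-\omega_\lambda)=I(\nu_r)+2\int g_\lambda\,\rd\nu_r.
\]
The mutual energy of the circles about $z$ and $z'$ is at most $-\log\max\{r,|z-z'|\}$. Therefore
\begin{equation}\label{eq:reg}
 n^2I(\nu_r-\omega_\lambda)+\sum_{z\ne z'}\log^+\frac r{|z-z'|}\le n\log^2n+n\log\frac1r+Cn^2r^\alpha.
\end{equation}
This gives the inequality of (T2) for $S$, first for $r\ge n^{-1/\alpha}$ and then for all $r$ by monotonicity. With $r=n^{-1/\alpha}$, it also shows that the uniform measure on $S$ is weakly close to $\omega_\lambda$ when $n$ is large.

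Set $T:=\lfloor\sqrt{\log N}\rfloor$. We apply the above to the sets $\{y_k:k<jN/T\}$, $1\le j\le T$. We also apply it to the set $Y^+$ formed by $Y$, the preperiodic critical points, and their first $N$ iterates.

Since $Y^+$ is a union of at most $d$ orbit segments, it contains a bounded number of {\itshape merging pairs}, by which we mean pairs $z\ne z'$ with $f(z)=f(z')$. Each difference $z-z'$ has bounded height. So all merging pairs satisfy $|z-z'|\ge1/N$, except for a proportion $O(1/\log N)$ of the conjugates.

Altogether we discard a proportion $o(1)$ of the conjugates. Since $\lambda_*\in X$, Theorem \ref{th:FG}(ii) lets us choose among the others a sequence converging to $\lambda_*$. Then (T1) and (T2) hold, and (T2) holds for $Y^+$ too.

Suppose that (T3) fails for $y,y'$. Since $f$ is uniformly Lipschitz on its filled-in Julia set, we have
\[
 |f^j(y)-f^j(y')|\le\exp(-N^{3/5}/2)<1/N\qquad(0\le j<\gamma N^{3/5}).
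\]
So these pairs never merge, and they are distinct ordered pairs in $Y^+$. For $r=N^{-1/\alpha}$ they contribute at least $\gamma N^{6/5}$ to the sum in (T2) for $Y^+$. This is a contradiction.
\end{proof}

We keep such a sequence. An interval of integers is {\itshape admissible} if it lies in $[0,N-N^{3/5}]$ when $Y$ is the orbit, and if it has at most $N$ elements when $Y$ is the cycle.

\begin{lemma}\label{th:shrink}
For every $\varepsilon>0$ there is $\gamma>0$ such that the following hold for large $i$.
\begin{enumerate}
\item[(S1)] If $[k,k+\varepsilon N]$ is admissible and $n\ge\varepsilon N$, then $\diam P_n(y_k)\le e^{-\gamma N}$.
\item[(S2)] If $I\subset[0,N)$ is admissible and $\#I\ge\varepsilon N$, then $\sum_{n\in I}1/\deg P_n(y_0)\ge\gamma N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use hyperbolic times in the style of Alves--Bonatti--Viana \cite{ABV}. Let $I$ be an admissible interval with $\#I\ge\varepsilon N$ and first element $k$. Let $\delta(z)$ be the distance from $z$ to the critical set. For each critical point $c$, call {\itshape special} one index $j\in I$ that minimizes $|y_j-c|$. By (T3), $\delta(y_j)\ge\frac12\exp(-N^{3/5})$ for every non-special $j\in I$.

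Let $M(t)$ be the number of points of $Y$ within $e^{-t}$ of $c$. For $t\ge3$, (T2) with $r=e^{-t/2}$ gives
\[
 M(t)-1\le C\bigl(Ne^{-\alpha t/4}+(N/t)^{1/2}\log N\bigr).
\]
Integrating up to $t=N^{3/5}+1$, we obtain for every small fixed $r$
\begin{equation}\label{eq:loss}
 \sum_{j\in I\text{ non-special},\ \delta(y_j)<r}\log\frac1{\delta(y_j)}\le Cr^{\alpha/5}N+o(N).
\end{equation}

Set
\[
 \tau(z):=\begin{cases}\log|f'(z)|-1/10&\text{if }\delta(z)\ge r,\\ (d+1)\log\delta(z)&\text{if }\delta(z)<r.\end{cases}
\]
On the filled-in Julia set, $\tau\le C_1$ with $C_1$ independent of $r$. Fix $\theta>0$, small in terms of $\varepsilon$ and $d$. Apply (T1) to the function $\log\max\{|f_*'|,r^{d-1}\}$, whose $\omega_*$-integral is at least $\log2$. Together with \eqref{eq:loss}, this shows that for $r$ small enough
\begin{equation}\label{eq:Birk}
 \sum_{j\in I'}\tau(y_j)\ge\frac{\#I'}2-\theta N
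\end{equation}
for every interval $I'\subset I$ without special indices.

For a continuum $E\ni z$ we have
\[
 \diam E\le C(\diam f(E))^{1/d},\qquad|f'(z)|\diam E\le C\diam f(E).
\]
The first inequality follows by comparing capacities, and the second is Pommerenke's \cite{Pommerenke}. Also $|f'(z)|\ge\delta(z)^{d-1}$. Hence, for $r$ small, there is $s_0\in(0,r)$ such that for $z$ in the filled-in Julia set
\begin{equation}\label{eq:pull}
 \diam f(E)\le s_0\quad\text{implies}\quad\diam E\le e^{-\tau(z)}\diam f(E).
\end{equation}
By Lemma \ref{th:pieces}, there is $\ell$ such that the pieces of $f_*$ of depth $\ell$ and diameter $<s_0$ have total measure $>1-1/(20C_1)$.

Choose an interval $I'\subset I$ without special indices, of length $L\ge\varepsilon N/(2d)$, and such that $I'+\ell\subset I$. Let $u$ be its first element, and set $S_n:=\sum_{u\le j<n}\tau(y_j)$. By \eqref{eq:Birk}, $S_n$ reaches $L/3$ on $I'$, and its increments are at most $C_1$. So at least $L/(7C_1)$ integers $n\in I'$ satisfy
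\[
 S_n=\max_{u\le j\le n}S_j\ge L/6.
\]
By (T1), at least $L/(20C_1)$ of them also satisfy $\diam P_\ell(y_n)<s_0$. For such $n$, descending induction with \eqref{eq:pull} gives
\begin{equation}\label{eq:hyp}
 \diam P_{n+\ell-j}(y_j)\le s_0e^{S_j-S_n}\le s_0\qquad(u\le j\le n).
\end{equation}

For $u\le j<n$, these pieces contain no critical point. This is clear if $\delta(y_j)\ge r$. Otherwise the image piece has diameter at most $s_0e^{\tau(y_j)}=s_0\delta(y_j)^{d+1}$, so the piece itself has diameter at most $Cs_0\delta(y_j)^2<\delta(y_j)$.

At $j=u$ the diameter in \eqref{eq:hyp} is at most $e^{-L/6}$. We pull this piece back further to $y_k$. At each of the at most $d-1$ special indices, a diameter $s$ becomes at most $Cs^{1/d}$. Between them, by \eqref{eq:Birk} and \eqref{eq:pull}, it grows by a factor at most $e^{\theta N}$. If $\theta$ is small enough, the diameters stay below $e^{-\gamma N}$ throughout. This proves (S1).

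For (S2), let $n$ be as above. Since $n-u\ge L/(6C_1)$, the pieces $P_{n+\ell-j}(y_j)$ with $0\le j<u$ are exponentially small by (S1). By (T3), each critical point lies in at most one of them. Hence $\deg P_{n+\ell}(y_0)\le d^{d+\ell}$ for at least $L/(20C_1)$ values of $n$.
\end{proof}

\section{Proof of Theorem \ref{th:disc}}\label{sec:disc}

Suppose that (i) fails. The set of regular non-transversal parameters is Galois invariant. So it contains a sequence $\lambda_i\to\lambda_*$ as in Section \ref{sec:Galois}. We write $\lambda_0$ for $\lambda_i$ with $i$ large, and set $z_k:=a_k(\lambda_0)$ and $\Omega_n:=\Omega_n(\lambda_0)$. Along a subsequence, the cycle of $z_m$ is always repelling, always persistent, or always neither. We exclude these cases in turn, and then prove (ii).

\subsection{Repelling cycles}
Let $\psi_\lambda$ and $\rho(\lambda)$ be the Poincar\'e function and the multiplier of the continuation of $z_m$. Write $a_m(\lambda)=\psi_\lambda(u(\lambda))$, where $u$ vanishes to order $e\ge2$ at $\lambda_0$. Let $t_0$ be a point of least modulus with $g_{\lambda_0}(\psi_{\lambda_0}(t_0))=\epsilon_1$. Continue $\psi_{\lambda_0}(t_0)$ to the holomorphic function $y$ on $U$ for which $\varphi_\lambda(y(\lambda))$ is constant.

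Set $n:=m+kp$ with $k$ large. By (U4) and \eqref{eq:dom}, $y(\lambda)$ is not a critical value of $f_\lambda^n$ for $\lambda\in\Omega_n$. So the solutions $w$ of $f_\lambda^n(w)=y(\lambda)$ are holomorphic on $\Omega_n$, and $G_w\equiv\epsilon_{n+1}$. Likewise $\psi_{\lambda_0}'(t_0)\ne0$, so $y(\lambda)=\psi_\lambda(t(\lambda))$ near $\lambda_0$ for a holomorphic $t$ with $t(\lambda_0)=t_0$.

Using the branch of $f_\lambda^{-m}$ that sends $z_m$ to $z_0$ at $\lambda_0$, define on a neighborhood of $\lambda_0$ independent of $k$
\[
 w(\lambda):=f_\lambda^{-m}\bigl(\psi_\lambda(t(\lambda)/\rho(\lambda)^k)\bigr).
\]
Its germ at $\lambda_0$ is that of one of the solutions above, and $w(\lambda_0)\in P_n(z_0)$ by the choice of $t_0$. Use the coordinate $s$ of \eqref{eq:rescale}. For large $k$, a fixed connected neighborhood of the star $\{s:s^e\in[0,t_0]\}$ lies in $\Omega_n$. It contains $e$ solutions of $\rho^ku=t$, that is, $e$ zeros of $a-w$. This contradicts Lemma \ref{th:one}.

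\subsection{Persistent cycles}
Let $b$ be the persistent point with $b(\lambda_0)=z_m$. Here $p$ is bounded and $m\to\infty$, and $Y$ is the orbit. For $\lambda\in\Omega_m$ and $0\le k\le m$, set $P^k(\lambda):=P_{m-k}(a_k(\lambda))$.

\begin{claim}\label{cl:pers}
Let $k<m$, and let $c$ be a critical point. If $c(\lambda_1)\in P^k(\lambda_1)$ and $c_{m-k}(\lambda_1)=b(\lambda_1)$ for some $\lambda_1\in\Omega_m$, then $c_{m-k}\equiv b$.
\end{claim}

\begin{proof}
The point $c$ is not escaping. By (U1) and (U3), it suffices to exclude that $c$ is active on $X\cap U$. So suppose that it is. Note that $c(\lambda)\in P^k(\lambda)$ throughout $\Omega_m$.

If $c$ is entangled and $k\le m/2$, then $c(\lambda_0)$ is preperiodic, and it lies within $e^{-\gamma m}$ of $z_k$ by (S1). So $c(\lambda_0)=z_k$ by (T3), against the regularity of $\lambda_0$. By Theorem \ref{th:slow}, it follows that $c$ is slow or $k>m/2$.

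Fix $\varepsilon\in(0,1/2)$ with $(1+\eta)(1-\varepsilon)\ge1$, where $\eta$ works for all slow critical points. Set $n:=\lceil(1-\varepsilon)m\rceil$. In both cases $d^{m-k}G_c$ is bounded on $\Omega_n$ independently of $i$ and $k$, and hence so is $c_{m-k}$. By (S2) and \eqref{eq:pmod}, $\Mod(\Omega_n,\Omega_m)\to\infty$. Since $c_{m-k}-b$ vanishes at $\lambda_1$, we get $|c_{m-k}-b|<r_0$ on $\Omega_m$ for large $i$. By (U2), $G_c\equiv0$ on $\Omega_m$. But $\Omega_m$ meets $X$, where $c$ is active. This is a contradiction.
\end{proof}

Consider the sets
\[
 Z_k:=\{(\lambda,z):\lambda\in\Omega_m,\ z\in P^k(\lambda),\ f_\lambda^{m-k}(z)=b(\lambda)\}.
\]
We show by descending induction that each $Z_k$ is a disjoint union of holomorphic graphs over $\Omega_m$. This is clear for $k=m$. Assume it for $k+1$. Near a non-critical point, $Z_k$ is a graph by the implicit function theorem. If $Z_k$ meets the graph of a critical point $c$, then by Claim \ref{cl:pers} the graph of $c_1$ is a component of $Z_{k+1}$. As $c$ has constant multiplicity, $Z_k$ coincides locally with the graph of $c$. So $Z_k$ is an unramified finite cover of the simply connected domain $\Omega_m$, as required.

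Let $w$ be the function whose graph in $Z_0$ passes through $(\lambda_0,z_0)$. Then $G_w\equiv0$, so $a-w$ has a simple zero at $\lambda_0$ by Lemma \ref{th:one}. Since $\lambda_0$ is regular, it is transversal. This is a contradiction.

\subsection{Non-repelling cycles that are not persistent}
Let $\mathcal C$ be the curve $\{f_\lambda^p(z)=z\}$. Let $\pi:\mathcal C\to B$ be its projection, which is finite, and regard $\rho=(f_\lambda^p)'(z)$ as a function on $\mathcal C$. Where $\rho\ne1$, the map $\pi$ is a local isomorphism.

\begin{claim}\label{cl:W}
There is a component $W$ of $\{|\rho|<1\}\subset\mathcal C$ such that $(\lambda_0,z_m)\in\overline W$, $\rho(W)=\bD$, and $\pi(W)\subset\Omega_n$ for every $n$. Moreover, $p\to\infty$.
\end{claim}

\begin{proof}
We first find an arc ending at $\lambda_0$ along which the cycle is attracting and attracts $a$. This is clear if $|\rho(\lambda_0)|<1$. Otherwise $\rho(\lambda_0)$ has modulus $1$ and is not a root of unity, and $\rho-\rho(\lambda_0)$ vanishes to a finite order $k$, since the cycle is not persistent. A polynomial change of variable, holomorphic in $\lambda$, puts $f_\lambda^p$ in the form
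\[
 w\mapsto\rho(\lambda)w+O(w^{k+2}).
\]
So the basin contains $\{|w|^{k+1}<\gamma(1-|\rho|)\}$. Along a suitable segment ending at $\lambda_0$ we have $1-|\rho|\ge\gamma|\lambda-\lambda_0|^k$, whereas the coordinate of $a_m$ is $O(|\lambda-\lambda_0|)$. This gives the arc.

Let $W$ be the component of $\{|\rho|<1\}\cap\pi^{-1}(U)$ containing the lift of this arc. If $\pi(W)$ met $X$, then (U2) and analytic continuation along $W$ would make our cycle persistent. So the connected set $\pi(W)$ avoids $X$ and meets $\{G_a=0\}$. Hence it lies in $\{G_a=0\}$, and therefore in every $\Omega_n$. In particular $\pi(W)\Subset U$. Thus $W$ is a relatively compact component of $\{|\rho|<1\}$, and $\rho:W\to\bD$ is proper, hence onto.

For each $p$, the set $\{|\rho|<1\}$ has finitely many components, while $\pi(W)$ shrinks to $\lambda_*$ as $i\to\infty$. So $p\to\infty$.
\end{proof}

We will reach a contradiction by showing that $\rho$ is almost constant on $W$.

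\smallskip
{\itshape Step 1: the return map.}
Set $y_k:=z_{m+k}$, $F:=f^p$, and $Q_j:=P_{jp}(y_0)$. Let $d_j$ be the degree of $F:Q_{j+1}\to Q_j$, and set $D_j:=d_1\cdots d_j$.

By (S1) and (T3) for the cycle, the pieces $P_{\lceil p/2\rceil}(y_k)$, $0\le k<p$, have diameter at most $e^{-\gamma p}$, are pairwise disjoint, and contain no preperiodic critical point. They contain no escaping critical point either. By Theorem \ref{th:slow}, {\itshape every critical point in them is slow.} Their disjointness gives $d_j\le d^d$. Since $y_0$ is not repelling, Schwarz's lemma gives $d_j\ge2$.

For $p/2\le n<p$ and $j\ge1$, we have $\deg P_{n+jp}(y_0)\le d^dD_j\deg P_n(y_0)$. So (S2) gives
\begin{equation}\label{eq:pass}
 \sum_{jp\le n<(j+1)p}\frac1{\deg P_n(y_0)}\ge\frac{\gamma p}{D_j}.
\end{equation}
Define $q$ by $D_q\le p<D_{q+1}$. Then $q\to\infty$ and $q\le\log_2p$.

\smallskip
{\itshape Step 2: a large parapiece.}
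Fix $A>0$. We show that for large $i$ there is $n\ge2p$ such that
\begin{equation}\label{eq:big}
 \Mod(\Omega_n,\pi(W))\ge A,\qquad G_c<\epsilon_{(q+2)p}\ \text{ on }\Omega_n\text{ for every slow }c.
\end{equation}

If $m>p^{3/2}$, take $n:=\lfloor m/2\rfloor$. The first property follows from \eqref{eq:pmod} and (S2) for the orbit. The second follows from \eqref{eq:dom}, since $n>(q+2)p$.

Now let $m\le p^{3/2}$. We first check that $f^m$ has degree at most $d^d$ on $P_{m+l}(z_0)$ for every $l\ge p$. Otherwise some critical point lies in both $P_{m+l-k}(z_k)$ and $P_{m+l-k'}(z_{k'})$, where $k<k'<m$. Then $z_k$ lies in the latter piece, and applying $f^{m-k'}$ gives $z_{m-k'+k}\in P_l(z_m)$. These two distinct points of the orbit are then within $e^{-\gamma p}$ of each other. This contradicts (T3) for the orbit, since $(m+p)^{3/5}\le2p^{9/10}$.

Take $n:=m+(q-j_0)p$, where $j_0$ is a constant. By \eqref{eq:pmod} and \eqref{eq:pass},
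\[
 \Mod(\Omega_n,\pi(W))\ge\gamma p/D_{q-j_0}\ge\gamma2^{j_0},
\]
and we choose $j_0$ to make this exceed $A$. For slow $c$ we have $G_c\le C\epsilon_n^{1+\eta}<\epsilon_{(q+2)p}$ on $\Omega_n$ for large $i$, because $q\to\infty$. This proves \eqref{eq:big}.

\smallskip
{\itshape Step 3: a bound on the multipliers.}
The pieces of depth $\le2p$ move continuously over $\Omega_n$. So we have proper maps $F_\lambda:Q_2(\lambda)\to Q_1(\lambda)$, whose critical values are images of slow critical points under at most $p$ iterates of $f_\lambda$. By \eqref{eq:big}, these values lie in $\{g_\lambda<\epsilon_{(q+1)p}\}$. By induction on $j$, the pieces $Q_j$ with $j\le q+2$ therefore move continuously over $\Omega_n$. They remain nested and keep the degrees $d_j$.

Fix $\lambda\in\Omega_n$. All constants below are independent of $\lambda$, $i$ and $A$. By \eqref{eq:mod} and \eqref{eq:pass}, $\Mod(Q_1,Q_2)\ge\gamma p$. Pulling back the extremal harmonic function by $F_\lambda$ gives
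\[
 \Mod(Q_{j+1},Q_{j+2})\ge\Mod(Q_j,Q_{j+1})/d_j.
\]
In the other direction, $Q_3$ contains a disk of radius $e^{-Cp}$ by the H\"older estimate for $g_\lambda$, so $\Mod(Q_1,Q_3)\le Cp$. Almost every radial line of the annulus $Q_j\setminus\overline{Q_{j+2}}$ lifts to $d_{j+2}$ disjoint curves from $\partial Q_{j+3}$ to $\partial Q_{j+1}$. Hence
\[
 \Mod(Q_{j+1},Q_{j+3})\le\Mod(Q_j,Q_{j+2})/d_{j+2}.
\]
By the choice of $q$, we conclude that
\[
 \Mod(Q_{q+1},Q_{q+2})\ge\gamma,\qquad\Mod(Q_q,Q_{q+2})\le C.
\]

Let $w\in Q_{q+2}$ be a fixed point of $F_\lambda$, and identify $(Q_q,w)$ conformally with $(\bD,0)$. The second inequality bounds $\diam Q_{q+2}$ from below. The first then shows that $Q_{q+1}$ contains a disk of definite radius about $0$. Since $F_\lambda$ maps this disk into $\bD$, we obtain $|F_\lambda'(w)|\le C$.

Thus the polynomial $\prod_w(T-F_\lambda'(w))$, taken over the $d_{q+1}\le d^d$ fixed points in $Q_{q+2}(\lambda)$ with multiplicity, has holomorphic coefficients on $\Omega_n$, bounded independently of $A$. By \eqref{eq:big}, their oscillation on $\pi(W)$ tends to $0$ as $A\to\infty$. By continuity, every $(\lambda,z)\in W$ has $z\in Q_{q+2}(\lambda)$. So for large $A$, the set $\rho(W)$ lies in a union of $d^d$ arbitrarily small disks. This contradicts $\rho(W)=\bD$, and the proof of (i) is complete.

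\subsection{Proof of (ii)}
Denote the marked critical point by $c^0$, and let $e\ge2$ be its local degree. If an iterate $c^0_j$, $j\ge1$, is identically another critical point, there is nothing to prove. Otherwise we apply Section \ref{sec:para} to the marked point $c^0_1$. After the replacement made there, $a=c^0_{k_0}$ for some $k_0\ge1$.

By Lemma \ref{th:base}, $c^0(\lambda_*)$ is a point component, and its forward orbit contains no further critical point. So there is $j_0$ such that
\begin{equation}\label{eq:power}
 f_\lambda^{k_0}(z)-a(\lambda)=(z-c^0(\lambda))^eh(\lambda,z),\qquad h(\lambda,z)\neq0,
\end{equation}
for $\lambda$ near $\lambda_*$ and $z\in P_{j_0}(c^0(\lambda))$.

If (ii) fails, we may again take the exceptional parameters $\lambda_0=\lambda_i\to\lambda_*$ as in Section \ref{sec:Galois}, now with $p\to\infty$. Set $y_k:=c^0_k(\lambda_0)$.

Suppose that a critical point $c$ lies in the component of $K_{\lambda_0}$ containing $y_k$, where $0<k<p$. By hypothesis $c(\lambda_0)\ne y_k$. So $c(\lambda_0)$ is not preperiodic by (S1) and (T3), and $c$ is slow by Theorem \ref{th:slow}. Set $w:=c_{p-k}$, so that $w(\lambda_0)$ lies in the component of $c^0(\lambda_0)$. For large $n$, slowness gives $G_{w_{k_0}}<\epsilon_{n+1}$ on $\Omega_n$. Hence $w_{k_0}(\lambda)\in P_n(a(\lambda))$ and $w(\lambda)\in P_{j_0}(c^0(\lambda))$ there. By Lemma \ref{th:one}, $a-w_{k_0}$ has a simple zero in $\Omega_n$. This is impossible by \eqref{eq:power}.

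Consequently, for large $n$ and every $\lambda\in\Omega_n$, the map $f_\lambda^{p-k_0}$ sends $P_n(a(\lambda))$ conformally onto a piece containing $c^0(\lambda)$. Let $w(\lambda)$ now be the preimage of $c^0(\lambda)$ under this map. Then $G_w<\epsilon_{n+1}$ on $\Omega_n$, so the zero of $a-w$ at $\lambda_0$ is simple by Lemma \ref{th:one}. Hence $\lambda_0$ is a simple zero of $c^0_p-c^0$, which is a contradiction. This completes the proof of Theorem \ref{th:disc}, and with it that of Theorem \ref{th:main}. \qed

\begin{thebibliography}{99}

\bibitem{ABV} J.~F. Alves, C. Bonatti and M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. \textbf{140} (2000).

\bibitem{Baker} M. Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. \textbf{13} (2006).

\bibitem{BY} A. Bonifant and B. Young, \emph{Similarity at Misiurewicz maps in the cubic parameter curves}, arXiv:2510.26515.

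\bibitem{BH} B. Branner and J.~H. Hubbard, \emph{The iteration of cubic polynomials, I and II}, Acta Math. \textbf{160} (1988) and \textbf{169} (1992).

\bibitem{CDMZ} P. Corvaja, J. Demeio, D. Masser and U. Zannier, \emph{On the torsion values for sections of an elliptic scheme}, arXiv:1909.01253.

\bibitem{DH} A. Douady and J.~H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes}, Publ. Math. Orsay, 1984--1985.

\bibitem{Dujardin} R. Dujardin, \emph{The supports of higher bifurcation currents}, Ann. Fac. Sci. Toulouse Math. \textbf{22} (2013).

\bibitem{DF} R. Dujardin and C. Favre, \emph{Distribution of rational maps with a preperiodic critical point}, Amer. J. Math. \textbf{130} (2008).

\bibitem{DFG} R. Dujardin, C. Favre and T. Gauthier, \emph{When do two rational functions have locally biholomorphic Julia sets?}, arXiv:2201.04116.

\bibitem{FGcont} C. Favre and T. Gauthier, \emph{Continuity of the Green function in meromorphic families of polynomials}, Algebra Number Theory \textbf{12} (2018); arXiv:1706.04676.

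\bibitem{FGbook} C. Favre and T. Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Ann. of Math. Stud. \textbf{214}, Princeton Univ. Press, 2022; arXiv:2004.13801.

\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006).

\bibitem{GNT} D. Ghioca, K.~D. Nguyen and T.~J. Tucker, \emph{Squarefree doubly primitive divisors in dynamical sequences}, arXiv:1608.01361.

\bibitem{HT} B. Hutz and A. Towsley, \emph{Misiurewicz points for polynomial maps and transversality}, arXiv:1309.4048.

\bibitem{JX} Z. Ji and J. Xie, \emph{DAO for curves}, arXiv:2302.02583.

\bibitem{Levin} G. Levin, \emph{Symmetries on Julia sets}, Math. Notes \textbf{48} (1990).

\bibitem{LSvS} G. Levin, W. Shen and S. van Strien, \emph{Transversality for critical relations of families of rational maps: an elementary proof}, arXiv:1702.02582.

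\bibitem{Milnor} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Ann. of Math. Stud. \textbf{160}, Princeton Univ. Press, 2006.

\bibitem{Okuyama} Y. Okuyama, \emph{Nevanlinna theory and value distribution in the unicritical polynomials family}, arXiv preprint, 2018.

\bibitem{Pommerenke} Ch. Pommerenke, \emph{On the derivative of a polynomial}, Michigan Math. J. \textbf{6} (1959).

\bibitem{Tan} Tan Lei, \emph{Similarity between the Mandelbrot set and Julia sets}, Comm. Math. Phys. \textbf{134} (1990).

\bibitem{UU1} D. Ulmer and G. Urz\'ua, \emph{Transversality of sections on elliptic surfaces with applications to elliptic divisibility sequences and geography of surfaces}, arXiv:1908.02208.

\bibitem{UU2} D. Ulmer and G. Urz\'ua, \emph{Bounding tangencies of sections on elliptic surfaces}, arXiv:2002.01906.

\end{thebibliography}

\end{document}
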